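\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[all]{xy}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{claim}{Claim}[lemma]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\MS}{\mathbf{MS}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\Cor}{\mathbf{Cor}}
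\newcommand{\lCor}{\mathrm{l}\mathbf{Cor}}
\newcommand{\DM}{\mathbf{DM}^{\mathrm{eff}}}
\newcommand{\lDM}{\mathbf{logDM}^{\mathrm{eff}}}
\newcommand{\bcube}{{\overline{\square}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\map}{map}

\title[Motivic spectra with finite coefficients]{Homotopy invariance of motivic spectra with finite coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every motivic spectrum in the sense of Annala, Hoyois and Iwasa is $\A^1$-invariant modulo any integer invertible on the base. Their category and that of Morel and Voevodsky therefore have the same $\ell$-complete objects away from the residue characteristics. At all primes, the obstruction to $\A^1$-invariance satisfies \'etale descent. The same argument identifies logarithmic motives with Voevodsky motives for torsion coefficients prime to the characteristic, and extends Weibel's theorem on $NK$ to localizing invariants which need not commute with filtered colimits.
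\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Throughout, $S$ is a quasi-compact and quasi-separated scheme, which may be derived. This paper compares two versions of stable motivic homotopy theory over $S$. The older one is the category $\SH_S$ of Morel and Voevodsky \cite{mv}, in which the affine line is contractible. The newer one is the category $\MS_S$ of \emph{motivic spectra} of Annala, Hoyois and Iwasa (\cite{ai}, \cite{ahi1}, \cite{ahi2}). It is obtained from Nisnevich sheaves of spectra on the category $\Sm_S$ of smooth $S$-schemes by imposing excision for elementary blow-ups and inverting $\P^1$. It contains $\SH_S$ as the full subcategory of $\A^1$-invariant objects. It also contains objects representing algebraic $K$-theory over a singular base, topological Hochschild homology, and Hodge, crystalline and syntomic cohomology.

For a presheaf of spectra $E$ on $\Sm_S$, the obstruction to $\A^1$-invariance is
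\[ NE(X)=\cofib\big(E(X)\to E(\A^1_X)\big). \]
In the case of $K$-theory, there is a classical restriction on its torsion.

\begin{thm}[Weibel \cite{weibel}]\label{thm:weibel}
Let $R$ be a commutative ring in which the integer $n$ is invertible. Then $n$ acts invertibly on $NK_i(R)$ for all $i$.
\end{thm}

Analogues have been found for many other theories. Tabuada \cite{tabuada} treated the $K$-theory of dg categories, and Sosnilo \cite{sosnilo} all localizing invariants which commute with filtered colimits. There are versions for reciprocity sheaves by Binda, Cao, Kai and Sugiyama \cite{bcks}, for higher Chow groups with modulus by Miyazaki \cite{miyazaki}, and for the motivic cohomology of equicharacteristic schemes by Elmanto and Morrow \cite{em}. Motives with modulus and finite coefficients are compared with Voevodsky motives in characteristic zero by Matsumoto \cite{matsumoto}, and rigidity and comparison theorems for logarithmic motives are the subject of Chen \cite{chen}.

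The classical explanation of Theorem \ref{thm:weibel} is an action of the ring of big Witt vectors (\cite{stienstra}, \cite{weibel}), in which $1/n$ is the power series $(1-t)^{1/n}$. To let a power series act, one truncates it. This needs a finiteness property of each individual class, such as an order of nilpotence or a modulus. A general motivic spectrum has no such property. As far as we know, it has remained open whether Theorem \ref{thm:weibel} holds for all objects of $\MS_S$, that is, whether $\MS_S$ contains any torsion theory away from the residue characteristics which is not already in $\SH_S$.

We settle this question. Write $M(X)\in\MS_S$ for the suspension spectrum of $X\in\Sm_S$, and $L_{\A^1}:\MS_S\to\SH_S$ for the localization.

\begin{thm}[Theorem \ref{thm:MS}]\label{thm:MSintro}
An integer $n\geq 1$ acts invertibly on the fibre of $M(\A^1_S)\to M(S)$ if and only if $n$ is invertible on $S$. In that case
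\[ E/n\simeq (L_{\A^1}E)/n\quad\text{for every } E\in\MS_S. \]
For every prime $\ell$ invertible on $S$, the inclusion $\SH_S\subset\MS_S$ is an equivalence on $\ell$-complete objects:
\[ (\SH_S)^\wedge_\ell\simeq(\MS_S)^\wedge_\ell . \]
\end{thm}

In particular, over a base of characteristic zero a motivic spectrum is glued from its $\A^1$-localization and its rationalization (Corollary \ref{cor:fracture}).

The proof uses very little of the structure of $\MS_S$. We call a Nisnevich sheaf with values in a stable $\infty$-category a \emph{$\P^1$-theory} if restriction to $0\in\P^1$ is homotopic to restriction to $\infty$, and if the automorphisms $z\mapsto a^2z$ of $\P^1$ act trivially (Definition \ref{def:theory}). We do not ask for transfers, an orientation or any finiteness.

\begin{thm}[Theorems \ref{thm:div} and \ref{thm:descent}]\label{thm:general}
Let $E$ be a $\P^1$-theory on $\Sm_S$.
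\begin{enumerate}
\item If $n$ is invertible on $X\in\Sm_S$, then $n$ acts invertibly on $NE(X)$.
\item The presheaf $NE$ is a sheaf for the \'etale topology.
\end{enumerate}
\end{thm}

Part (2) holds integrally, including at the residue characteristics. Its prototype is van der Kallen's descent theorem for $NK$ \cite{vdk}. Besides motivic spectra, Theorem \ref{thm:general} applies to all $\P^1$-invariant Nisnevich sheaves of spectra and to all localizing invariants (Corollaries \ref{cor:P1} and \ref{cor:loc}). For the logarithmic motives of Binda, Park and \O stv\ae r \cite{bpo} it gives the following comparison, with no use of resolution of singularities.

\begin{thm}[Theorem \ref{thm:log}]
Let $k$ be a perfect field and let $n$ be invertible in $k$. Then removing the boundary defines an equivalence
\[ \lDM(k,\Z/n)\simeq\DM(k,\Z/n). \]
\end{thm}

The idea is to expand in partial fractions. Given a class $\alpha(x)$ on the affine line, consider the class
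\[ \alpha\Big(\frac{x}{1-z^n}\Big). \]
As a function of $z\in\P^1$, it has poles at the $n$-th roots of unity, and its values at $0$ and $\infty$ are $\alpha(x)$ and $\alpha(0)$. The difference of these values is a sum of local terms, one for each pole. Rotation of $\P^1$ preserves the class, fixes $0$ and $\infty$, and permutes the poles. So the $n$ local terms are equal, up to a correction which we compute.

\medbreak

The sections are arranged as follows.

In \S\ref{sec:prelim} we define $\P^1$-theories and list the facts that we quote about motivic spectra and logarithmic motives.

In \S\ref{sec:polar} we recover a class on $\A^1$ from polar parts on $\P^1$. The formula is a version of the reciprocity law for the local symbols of Rosenlicht and Serre \cite[Ch.~III]{serre}, with excision in the place of a modulus. It implies that $NE(X)\to NE(Z)$ is split injective for a sufficiently large class of finite \'etale covers $Z\to X$.

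In \S\ref{sec:div} and \S\ref{sec:descent} we prove the two parts of Theorem \ref{thm:general}.

In \S\ref{sec:MS} we deduce the results on motivic spectra and localizing invariants, and in \S\ref{sec:log} those on logarithmic motives.

\section{Preliminaries}\label{sec:prelim}

\begin{enumerate}[leftmargin=*]
\item\label{it:nis}
Let $\Sm_S$ be the category of smooth $S$-schemes of finite presentation. Our arguments work equally well if only separated ones are allowed, as will be the case in \S\ref{sec:log}. A \emph{Nisnevich square} is a cartesian square
\[\xymatrix{ V\ar[r]\ar[d] & Y\ar[d]^{q}\\ U\ar[r]^{j} & X }\]
in $\Sm_S$, where $j$ is an open immersion and $q$ is \'etale and an isomorphism over $X-U$.

Let $\sD$ be a stable $\infty$-category. A functor $E:\Sm_S^{\op}\to\sD$ is \emph{excisive} if $E(\emptyset)=0$ and $E$ takes Nisnevich squares to cartesian squares. A family of \'etale maps to $X$ is a \emph{Nisnevich cover} if every field-valued point of $X$ lifts to one of its members. Every Nisnevich cover has a finite subcover, and an excisive presheaf of spectra satisfies \v{C}ech descent for Nisnevich covers (see \cite[Appendix A]{bh}).

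\item
Derived schemes cause no extra difficulty. The \'etale site of a derived scheme is that of its classical truncation, and the diagrams of schemes in \S\ref{sec:polar} and \S\ref{sec:div} are obtained by base change from classical schemes.

\item\label{it:N}
For $E:\Sm_S^{\op}\to\sD$ and $X\in\Sm_S$, the zero section gives a natural decomposition
\[ E(\A^1_X)\simeq E(X)\oplus NE(X). \]
The projector onto $NE(X)$ is
\[ e=\id-o^*, \]
where $o:\A^1_X\to\A^1_X$ is the $X$-morphism $x\mapsto 0$. If $E$ is excisive, so is $NE$. Equalities of morphisms in $\sD$ are understood in the homotopy category.

\item\label{it:P1}
We write $z$ for the coordinate on $\P^1$, and $i_0,i_1,i_\infty:X\to\P^1_X$ for the indicated sections. For a unit $a$ on $X$, let $d_a$ be the automorphism $z\mapsto az$ of $\P^1_X$. Let $w$ be the involution $z\mapsto 1/z$.

Every $X$-automorphism of $\P^1_X$ acts on $\cofib(E(X)\to E(\P^1_X))$. The section $i_0$ splits off this object from $E(\P^1_X)$, compatibly with $d_a$. Hence $d_a$ acts as the identity on $E(\P^1_X)$ as soon as it does so on this cofibre.

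\item\label{it:MS}
We use the version of $\MS_S$ with Nisnevich descent, as in \cite{ahi2}. The following facts are from \cite{ahi1} and \cite{ahi2}.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $\MS_S$ is a presentably symmetric monoidal stable $\infty$-category. The functor $M:\Sm_S\to\MS_S$ is symmetric monoidal, sends $\emptyset$ to $0$, and takes Nisnevich squares to cocartesian squares. The fibre of $M(\P^1_S)\to M(S)=\one$ is $\otimes$-invertible.
\item\label{M2} The maps $M(i_0),M(i_1):\one\to M(\P^1_S)$ are homotopic. This is a special case of $\P$-homotopy invariance \cite[Th.~4.1]{ahi1}.
\item\label{M3} A morphism $T\to S$ induces an exact functor $\MS_S\to\MS_T$ extending base change of smooth schemes. If $T\in\Sm_S$, it has an exact left adjoint extending the forgetful functor $\Sm_T\to\Sm_S$.
\item\label{M4} Put $N_S=\fib(M(\A^1_S)\to\one)$. Then $\SH_S$ is the right orthogonal of the localizing $\otimes$-ideal of $\MS_S$ generated by $N_S$.
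\item\label{M5} Non-connective $K$-theory on $\Sm_S$ is represented in $\MS_S$.
\end{enumerate}
For $E\in\MS_S$ we write $E(X)=\map(M(X),E)$.

\item\label{it:log}
Let $k$ be a perfect field and $\Lambda$ a commutative ring. Let $\Cor$ and $\lCor$ be the categories of finite correspondences and of finite log correspondences over $k$. We regard $\DM(k,\Lambda)$ and $\lDM(k,\Lambda)$ as presentable stable $\infty$-categories. They are localizations of the derived categories of additive presheaves of $\Lambda$-modules on $\Cor$ and $\lCor$. The first is obtained by imposing Nisnevich excision and $\A^1$-invariance. We need the following facts from \cite{bpo} about the second.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} It is generated by the motives $M(X,D)$, where $X\in\Sm_k$ and $D$ is a strict normal crossing divisor. The functor $M$ is monoidal and takes strict Nisnevich squares to cocartesian squares. For $\bcube=(\P^1,\infty)$ we have $M(\bcube)\simeq\Lambda$. We abbreviate $M(X,\emptyset)$ to $M(X)$.
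\item\label{L2} For a smooth divisor $D\subset X$, deformation to the normal cone identifies the cofibre of $M(X,D)\to M(X)$ with the Thom motive of the normal bundle of $D$ \cite[\S7.5]{bpo}. By its construction, this identification commutes with automorphisms of the pair $(X,D)$.
\item\label{L3} Let $\lambda:\Cor\to\lCor$ equip a scheme with the trivial log structure, and let $\omega:\lCor\to\Cor$ remove the boundary. Then $\omega\lambda=\id$, and the open immersions define a natural transformation $\lambda\omega\to\id$. The functor $\omega$ induces a colimit-preserving functor
\[ \omega_\sharp:\lDM(k,\Lambda)\to\DM(k,\Lambda). \]
\end{enumerate}
\end{enumerate}

\begin{defn}\label{def:theory}
A \emph{$\P^1$-theory} on $\Sm_S$ with values in $\sD$ is an excisive functor $E:\Sm_S^{\op}\to\sD$ with the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The natural transformations $i_0^*,i_\infty^*:E(\P^1\times-)\to E$ are homotopic.
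\item\label{P2} For every $X\in\Sm_S$ and every unit $a$ on $X$, the automorphism $d_{a^2}$ induces the identity of $E(\P^1_X)$.
\end{enumerate}
\end{defn}

No coherence is required of the homotopies in \ref{P2}. Condition \ref{P1} is a variant of the axiom on the projective line used by Colliot-Th\'el\`ene, Hoobler and Kahn \cite{cthk}, following Gabber, as a substitute for homotopy invariance.

\section{Polar parts on the projective line}\label{sec:polar}

In this section $E:\Sm_S^{\op}\to\sD$ is excisive, and $X\in\Sm_S$. For a smooth $X$-scheme $U$ put
\[ [U]=E(\A^1\times U),\qquad B=[X]=E(\A^1_X). \]
The coordinate on the factor $\A^1$ is called $x$. We assume only that
\begin{equation}\label{eq:weakP1}
i_0^*=i_\infty^*:[\P^1_X]\to B,
\end{equation}
which follows from \ref{P1}.

Let $Z\subset\P^1_X$ be a closed subset with quasi-compact complement. The object of \emph{polar parts along $Z$} is
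\[ P_Z=\cofib\big([\P^1_X]\to[\P^1_X-Z]\big). \]
An inclusion $Z'\subset Z$ induces a map $P_{Z'}\to P_Z$.

\begin{lemma}\label{lem:MV}
If $Z=Z_1\sqcup\dots\sqcup Z_r$, with each $Z_j$ as above, then $\bigoplus_jP_{Z_j}\to P_Z$ is an equivalence.
\end{lemma}

\begin{proof}
By induction we may take $r=2$. The complements of $Z_1$ and $Z_2$ cover $\P^1_X$ and meet in $\P^1_X-Z$. The square of their values is cartesian, hence cocartesian. Taking cofibres of the maps out of $[\P^1_X]$ gives the assertion.
\end{proof}

Define $Q$ by the cofibre sequence
\begin{equation}\label{eq:Q}
[\P^1_X]\xrightarrow{(i_0^*,\,i_\infty^*)}B\oplus B\xrightarrow{\ \kappa\ }Q\xrightarrow{\ \partial\ }\Sigma[\P^1_X].
\end{equation}
By \eqref{eq:weakP1}, the difference map $(\id,-\id):B\oplus B\to B$ vanishes on $[\P^1_X]$. We choose a map
\[ \delta:Q\to B\quad\text{with}\quad\delta\kappa=(\id,-\id). \]
If $Z$ is disjoint from $0$ and $\infty$, restriction to these two sections defines a map $r:P_Z\to Q$.

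\begin{defn}
A \emph{monogenic cover} of $X$ is the zero scheme $Z\subset\A^1_X$ of a monic polynomial $f(z)$ of positive degree whose constant term and discriminant are units on $X$.
\end{defn}

Such a $Z$ is finite, \'etale and surjective over $X$. It is closed in $\P^1_X$ and disjoint from $0$ and $\infty$. The function
\[ \varphi(z)=f(0)/f(z) \]
is regular on $\P^1_X-Z$, with $\varphi(0)=1$ and $\varphi(\infty)=0$. Pullback along
\begin{equation}\label{eq:mult}
\A^1\times(\P^1_X-Z)\to\A^1_X,\qquad (x,z)\mapsto x\varphi(z),
\end{equation}
followed by passage to polar parts, gives a map
\[ \mu:B\to[\P^1_X-Z]\to P_Z. \]

\begin{lemma}\label{lem:rec}
For every monogenic cover $Z$ of $X$, the composite
\[ B\xrightarrow{\ \mu\ }P_Z\xrightarrow{\ r\ }Q\xrightarrow{\ \delta\ }B \]
is the projector $e$ onto $NE(X)$.
\end{lemma}

\begin{proof}
The map \eqref{eq:mult} restricts to the identity at $z=0$ and to $o$ at $z=\infty$. Hence $r\mu=\kappa\circ(\id,o^*)$, and $\delta r\mu=\id-o^*$.
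\end{proof}

\begin{prop}\label{prop:retract}
For every monogenic cover $q:Z\to X$, the map
\[ q^*:NE(X)\to NE(Z) \]
has a left inverse.
\end{prop}

\begin{proof}
Since $q$ is finite \'etale, we have $Z\times_XZ=\Delta\sqcup Z'$, where $\Delta$ is the diagonal. View $Z\times_XZ$ as the inverse image of $Z$ under $\P^1_Z\to\P^1_X$, and put
\[ W=\P^1_Z-Z',\qquad W^\circ=W-\Delta. \]
Then
\[\xymatrix{ W^\circ\ar[r]\ar[d] & W\ar[d]\\ \P^1_X-Z\ar[r] & \P^1_X }\]
is a Nisnevich square. So pullback is an equivalence
\[ \beta:P_Z\xrightarrow{\ \simeq\ }\cofib\big([W]\to[W^\circ]\big). \]
Since $W^\circ$ is a $Z$-scheme, the map $\A^1\times W^\circ\to\A^1_X$ obtained from \eqref{eq:mult} factors through $\A^1_Z$. Therefore $\beta\mu=\mu'q^*$ for a map
\[ \mu':E(\A^1_Z)\to\cofib\big([W]\to[W^\circ]\big). \]
Lemma \ref{lem:rec} now gives $e=(\delta r\beta^{-1}\mu')\,q^*$. As $q^*$ respects the decompositions of \S\ref{sec:prelim}\eqref{it:N}, the component of $\delta r\beta^{-1}\mu'$ from $NE(Z)$ to $NE(X)$ is the required left inverse.
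\end{proof}

\section{Divisibility away from the residue characteristics}\label{sec:div}

\begin{thm}\label{thm:div}
Let $E$ be a $\P^1$-theory on $\Sm_S$, and let $X\in\Sm_S$. Every integer which is invertible on $X$ acts invertibly on $NE(X)$.
\end{thm}

\begin{proof}
It suffices to treat a prime $\ell$ invertible on $X$. Put
\[ (m,n)=\begin{cases}(\ell,\ell)&\text{if $\ell$ is odd},\\ (8,4)&\text{if }\ell=2.\end{cases} \]
In both cases $\ell$ divides $n$ and $\binom n2$. Let $\Phi_m$ be the $m$-th cyclotomic polynomial, and put
\[ R=\Z[1/\ell][\xi]/(\Phi_m(\xi)),\qquad\zeta=\xi^2. \]
Then $\zeta$ is a primitive $n$-th root of unity, and $\zeta^i-\zeta^j$ is a unit of $R$ for $i\not\equiv j\pmod n$.

\medbreak\noindent{\bf Step 1:} The theorem holds if there is a morphism $X\to\Spec R$.

Use the notation of \S\ref{sec:polar} for the monogenic cover defined by $f=z^n-1$. Then $\varphi=1/(1-z^n)$, and $Z$ is the disjoint union of the sections
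\[ Z_j=\{z=\zeta^{-j}\},\qquad j\in\Z/n. \]
By Lemma \ref{lem:MV} we have $P_Z=\bigoplus_jP_{Z_j}$. Let $p_j$ be the projector of $P_Z$ onto the $j$-th summand.

The automorphism $d_\zeta$ preserves $Z$ and fixes the sections $0$ and $\infty$. It therefore acts by pullback on $P_Z$ and on the cofibre sequence \eqref{eq:Q}. Denote all these actions by $g$. We have
\begin{equation}\label{eq:equiv}
rg=gr,\qquad g\mu=\mu,\qquad p_j=g^jp_0g^{-j}.
\end{equation}
The first identity is the functoriality of restriction. The second holds because $\varphi\circ d_\zeta=\varphi$. For the third, note that $d_\zeta^{-1}(Z_j)=Z_{j+1}$, so that $g$ maps the summand $P_{Z_j}$ isomorphically onto $P_{Z_{j+1}}$.

Lemma \ref{lem:rec} and \eqref{eq:equiv} give
\begin{equation}\label{eq:norm}
e=\sum_{j=0}^{n-1}\delta\,r\,p_j\,\mu=\Big(\sum_{j=0}^{n-1}\delta g^j\Big)\,r\,p_0\,\mu .
\end{equation}
The map $\delta$ involved a choice, and it need not be invariant under $g$. Its variation is as follows.

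\begin{claim}
There is a map $c:\Sigma[\P^1_X]\to B$ such that $\delta g^j=\delta+j\,c\,\partial$ for all $j\geq0$.
\end{claim}

Indeed, $g$ is the identity on $B\oplus B$, so $(\delta g-\delta)\kappa=0$. By \eqref{eq:Q} we can write $\delta g-\delta=c\,\partial$. Condition \ref{P2}, applied to the scheme $\A^1_X$ and the unit $\xi$, says that $g$ is the identity on $[\P^1_X]$. Hence $\partial g=g\partial=\partial$, and the claim follows by induction on $j$.

Substituting in \eqref{eq:norm}, we obtain
\[ e=n\cdot\delta\,r\,p_0\,\mu+\binom n2\cdot c\,\partial\,r\,p_0\,\mu . \]
Thus $e=\ell t$ for an endomorphism $t$ of $B$. The component of $t$ from $NE(X)$ to itself is an inverse of $\ell$.

\medbreak\noindent{\bf Step 2:} The general case.

The polynomial $\Phi_m$ has constant term $1$, and its discriminant is a power of $\ell$ up to sign. It defines a monogenic cover $X'\to X$, and $X'$ maps to $\Spec R$. By Step 1, $\ell$ acts invertibly on $NE(X')$. By Proposition \ref{prop:retract}, $NE(X)$ is a retract of $NE(X')$, so $\ell$ acts invertibly on it as well.
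\end{proof}

\begin{remark}
Near the pole $z=1$, the function $t=1-z^n$ is an \'etale coordinate, and $z=(1-t)^{1/n}$. This is the Witt vector in the classical proof of Theorem \ref{thm:weibel}. Here it enters as an algebraic function, and so it never has to be truncated.
\end{remark}

For an arbitrary prime $\ell$, the theorem shows that $NE/\ell$ depends only on an \'etale neighbourhood of the locus where $\ell$ vanishes.

\begin{cor}
Let $E$ be a $\P^1$-theory and $\ell$ a prime. Let $Y\to X$ be an \'etale morphism in $\Sm_S$ which is an isomorphism over $\{\ell=0\}$. Then $NE(X)/\ell\simeq NE(Y)/\ell$.
\end{cor}

\begin{proof}
The maps $Y\to X$ and $X[1/\ell]\to X$ define a Nisnevich square. The excisive functor $NE/\ell$ vanishes on $X[1/\ell]$ and $Y[1/\ell]$ by Theorem \ref{thm:div}.
\end{proof}

\section{\'Etale descent}\label{sec:descent}

For a morphism $U\to X$, let $U_\bullet$ denote its \v{C}ech nerve.

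\begin{thm}\label{thm:descent}
Let $E:\Sm_S^{\op}\to\sD$ be an excisive functor satisfying \ref{P1}. For every \'etale surjection $U\to X$ in $\Sm_S$, we have
\[ NE(X)\simeq\Tot NE(U_\bullet). \]
In particular $NE$ is an \'etale sheaf.
\end{thm}

We first check that there are enough monogenic covers.

\begin{lemma}\label{lem:refine}
For every \'etale surjection $U\to X$ in $\Sm_S$, there are a finite Nisnevich cover $\{V_i\to X\}$ and monogenic covers $Z_i\to V_i$ such that each $Z_i\to X$ factors through $U$.
\end{lemma}

\begin{proof}
We will take the $V_i$ affine, so we may assume that $X$ is classical. Let $y\in X$, and choose $u\in U$ over $y$. The extension $k(u)/k(y)$ is finite and separable, so it has a nonzero primitive element. Lift its minimal polynomial to a monic polynomial $f$ over the henselization $\sO^h_{X,y}$. The constant term and the discriminant of $f$ are units.

The ring $\sO^h_{X,y}[z]/(f)$ is henselian local with residue field $k(u)$. As $U\to X$ is \'etale, the point $u$ extends to an $X$-morphism from its spectrum to $U$. By finite presentation, the polynomial, the two units and this morphism are defined over an affine \'etale neighbourhood $V_y\to X$ of $y$ with trivial residue extension. The $V_y$ form a Nisnevich cover, and we take a finite subcover.
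\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
Composing with $\map(A,-)$ for $A\in\sD$, we may assume that $\sD$ is the category $\Sp$ of spectra. All products in this proof are over $X$. For $T\in\Sm_X$ put
\[ K(T)=\fib\big(NE(T)\to\Tot NE(T\times U_\bullet)\big). \]
This is an excisive presheaf, and we have to show that $K(X)=0$. If $T\to X$ factors through $U$, the augmented simplicial object $T\times U_\bullet\to T$ is split, and so $K(T)=0$.

Consider the functor
\[ E':\Sm_X^{\op}\to\Fun(\Sm_X^{\op},\Sp),\qquad E'(Y)=E(Y\times-). \]
It is excisive. Because the homotopy in \ref{P1} is natural, $E'$ satisfies \eqref{eq:weakP1} over every $Y\in\Sm_X$. Take $Z_i\to V_i$ as in Lemma \ref{lem:refine}. Proposition \ref{prop:retract} applied to $E'$ shows that $NE(V_i\times-)$ is a retract of $NE(Z_i\times-)$ as a presheaf of spectra on $\Sm_X$. Consequently $K(V_i\times T)$ is a retract of $K(Z_i\times T)=0$ for every $T\in\Sm_X$.

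Put $V=\coprod_iV_i$. Then $K$ vanishes on every term of $V_\bullet$. Nisnevich descent gives $K(X)\simeq\Tot K(V_\bullet)=0$.
\end{proof}

\section{Relation with motivic spectra}\label{sec:MS}

\begin{prop}\label{prop:MS}
The functor $M$, viewed as a functor $\Sm_S^{\op}\to\MS_S^{\op}$, is a $\P^1$-theory. Hence so is $X\mapsto E(X)$ for every $E\in\MS_S$.
\end{prop}

\begin{proof}
Excision is part of \ref{M1}. By \ref{M2} we have $M(i_0)\simeq M(i_1)$ over $S$. Composing with $M(w)$ gives $M(i_\infty)\simeq M(i_1)$. Tensoring the resulting homotopy $M(i_0)\simeq M(i_\infty)$ with $M(X)$ proves \ref{P1}.

Condition \ref{P2} is the familiar relation $\langle a^2\rangle=1$ (see \cite{hoyois} for the Milnor--Witt relations in $\MS_S$). Here is a direct argument. By \ref{M3} we may work in $\MS_X$. There the fibre of $M(\P^1_X)\to\one$ is invertible, so its automorphism group in the homotopy category is that of $\one$, which is abelian. The commutator
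\[ d_{a^2}=d_a\,w\,d_a^{-1}\,w^{-1} \]
therefore acts trivially on it. We conclude by \S\ref{sec:prelim}\eqref{it:P1}.
\end{proof}

\begin{thm}\label{thm:MS}
Let $n\geq1$ be an integer.
\begin{enumerate}
\item $n$ acts invertibly on $N_S=\fib(M(\A^1_S)\to\one)$ if and only if $n$ is invertible on $S$.
\item If $n$ is invertible on $S$, it acts invertibly on the fibre of $E\to L_{\A^1}E$ for every $E\in\MS_S$. In particular $E/n\in\SH_S$.
\item If a prime $\ell$ is invertible on $S$, then $(\SH_S)^\wedge_\ell=(\MS_S)^\wedge_\ell$.
\item For every $E\in\MS_S$, the presheaf $NE$ on $\Sm_S$ is an \'etale sheaf.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Sufficiency follows from Proposition \ref{prop:MS} and Theorem \ref{thm:div}. Conversely, suppose that $S$ has a residue field $k$ whose characteristic $p$ divides $n$. Put $A=k[\epsilon]/(\epsilon^2)$. If $n$ acted invertibly on $N_S$, it would act invertibly on $NK_1(A)$, by \ref{M3} and \ref{M5}. But the unit $1+\epsilon x$ of $A[x]$ defines an element of order $p$ in this group.

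(2) By \ref{M4}, the fibre of $E\to L_{\A^1}E$ lies in the localizing $\otimes$-ideal $\mathcal{I}$ generated by $N_S$. The objects on which $n$ acts invertibly form a localizing $\otimes$-ideal. By (1) it contains $\mathcal{I}$.

(3) An $\ell$-complete object of $\MS_S$ is right orthogonal to all objects on which $\ell$ acts invertibly. It is therefore right orthogonal to $\mathcal{I}$, and lies in $\SH_S$. Since $\SH_S$ is closed under limits in $\MS_S$, an object of $\SH_S$ is $\ell$-complete in one category if and only if it is so in the other.

(4) This follows from Proposition \ref{prop:MS} and Theorem \ref{thm:descent}.
\end{proof}

\begin{cor}\label{cor:fracture}
Let $\Lambda\subset\Q$ be a subring such that $S$ is a $\Lambda$-scheme. For every $E\in\MS_S$, the following square is cartesian:
\[\xymatrix{ E\ar[r]\ar[d] & L_{\A^1}E\ar[d]\\ E\otimes\Lambda\ar[r] & (L_{\A^1}E)\otimes\Lambda. }\]
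Here $-\otimes\Lambda$ denotes inversion of the primes which are units in $\Lambda$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:MS}(2), these primes already act invertibly on the fibre of the top row.
\end{proof}

Theorem \ref{thm:general} also applies before any stabilization with respect to $\P^1$, for instance to $\P^1$-local objects of the kind studied by Ayoub \cite{ayoub}.

\begin{cor}\label{cor:P1}
Let $E$ be a Nisnevich sheaf of spectra on $\Sm_S$ such that $E(X)\to E(\P^1_X)$ is an equivalence for all $X$. Then $NE$ is an \'etale sheaf, and $E/n$ is $\A^1$-invariant for every $n$ invertible on $S$.
\end{cor}

\begin{proof}
Both $i_0^*$ and $i_\infty^*$ are inverse to the natural equivalence $E\to E(\P^1\times-)$, which gives \ref{P1}. Condition \ref{P2} follows from \S\ref{sec:prelim}\eqref{it:P1}.
\end{proof}

Let $R$ be a commutative ring. By a \emph{localizing invariant} over $R$ we mean a functor $L$ from small idempotent complete $R$-linear stable $\infty$-categories to a stable $\infty$-category, which takes exact sequences to cofibre sequences. We impose no condition on filtered colimits. Under that additional condition, the next statement is due to Sosnilo \cite{sosnilo}.

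\begin{cor}\label{cor:loc}
Let $L$ be a localizing invariant over $R$, and let $n$ be invertible in $R$. For every $R$-linear category $\sA$ as above, $n$ acts invertibly on the cofibre of
\[ L(\sA)\to L(\sA\otimes_R\Perf(R[x])). \]
\end{cor}

\begin{proof}
We show that $E(X)=L(\sA\otimes_R\Perf(X))$ is a $\P^1$-theory on $\Sm_R$. It is excisive by the localization and excision theorems for perfect complexes \cite{tt}, since $\sA\otimes_R-$ preserves exact sequences.

Let $\pi:\P^1_X\to X$ be the projection. By Beilinson's semiorthogonal decomposition, the functors $\pi^*$ and $\pi^*(-)\otimes\sO(-1)$ induce a natural equivalence
\[ b:E(X)\oplus E(X)\xrightarrow{\ \simeq\ }E(\P^1_X). \]
The restrictions of $\sO(-1)$ to $0$ and $\infty$ are trivial over $R$. So $i_0^*b$ and $i_\infty^*b$ are both naturally homotopic to the sum map, which gives \ref{P1}. Since $d_a^*\sO(-1)\simeq\sO(-1)$, we have $d_a^*b=b$, which gives \ref{P2}. Now apply Theorem \ref{thm:div}.
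\end{proof}

\section{Relation with logarithmic motives}\label{sec:log}

We keep the notation of \S\ref{sec:prelim}\eqref{it:log}.

\begin{lemma}\label{lem:log}
For any $\Lambda$, the functor $M:\Sm_k^{\op}\to\lDM(k,\Lambda)^{\op}$ is a $\P^1$-theory.
\end{lemma}

\begin{proof}
Excision is part of \ref{L1}. The points $0$ and $1$ of $\P^1$ lift to $\bcube$, and both lifts induce inverses of the equivalence $M(\bcube)\to\Lambda$. Hence $M(i_0)\simeq M(i_1)$, and \ref{P1} follows as in Proposition \ref{prop:MS}.

For \ref{P2}, let $F$ be the fibre of $M(\P^1_X)\to M(X)$. By \ref{L1} the natural map
\[ F\to\cofib\big(M(\P^1_X,\infty)\to M(\P^1_X)\big) \]
is an equivalence. It commutes with the $X$-automorphisms of $\P^1_X$ which fix $\infty$. A translation $z\mapsto z+b$ is given in the coordinate $u=1/z$ by $u\mapsto u/(1+bu)$, so it acts trivially on the normal bundle of $\infty$. By \ref{L2} it acts trivially on $F$, and so does its conjugate by $w$.

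The matrix $\mathrm{diag}(a,a^{-1})$ is a product of upper and lower unipotent matrices. Thus $d_{a^2}$ acts trivially on $F$, and we conclude by \S\ref{sec:prelim}\eqref{it:P1}.
\end{proof}

\begin{thm}\label{thm:log}
Let $n$ be invertible in $k$, and put $\Lambda=\Z/n$. For every $X\in\Sm_k$ and every strict normal crossing divisor $D$ on $X$, the map
\begin{equation}\label{eq:open}
M(X-D)\to M(X,D)
\end{equation}
is an equivalence in $\lDM(k,\Lambda)$. The functor
\[ \omega_\sharp:\lDM(k,\Lambda)\to\DM(k,\Lambda) \]
is an equivalence.
\end{thm}

\begin{proof}
By Lemma \ref{lem:log} and Theorem \ref{thm:div}, $n$ acts invertibly on the fibre of $M(\A^1)\to\Lambda$. It also acts as zero. Therefore
\begin{equation}\label{eq:A1}
M(\A^1)\simeq\Lambda.
\end{equation}

\medbreak\noindent{\bf Step 1:} The map \eqref{eq:open} is an equivalence for $(X,D)=(\A^1,0)$.

Cover $(\P^1,0)$ by $(\A^1,0)$ and $\P^1-\{0\}$. Their intersection is $\Gm$, so
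\[ \cofib\big(M(\Gm)\to M(\A^1,0)\big)\simeq\cofib\big(M(\P^1-\{0\})\to M(\P^1,0)\big). \]
Both motives on the right map isomorphically to $\Lambda$, by \eqref{eq:A1} and \ref{L1}.

\medbreak\noindent{\bf Step 2:} The map \eqref{eq:open} is an equivalence in general.

Write $D=D_1+D'$ with $D_1$ irreducible. By induction on the number of components, it suffices to prove the vanishing of
\[ C(X)=\cofib\big(M(X-D_1,D'|_{X-D_1})\to M(X,D)\big). \]
We use the standard reduction to a trivial normal bundle, as in the purity theorem of \cite{mv}. By Mayer--Vietoris we may assume that there is an \'etale map $X\to\A^d$ such that $D_1=\{t_1=0\}$ and $D'$ is the inverse image of a union of other coordinate hyperplanes.

The scheme $X'=\A^1\times D_1$ is also \'etale over $\A^d=\A^1\times\A^{d-1}$. The part of $X\times_{\A^d}X'$ over $\{t_1=0\}$ is $D_1\times_{\A^{d-1}}D_1$, in which the diagonal is open and closed. Let $X''$ be obtained from $X\times_{\A^d}X'$ by removing the complement of this diagonal in $D_1\times_{\A^{d-1}}D_1$. Equip $X'$ and $X''$ with the divisors pulled back from $\A^d$.

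Both projections of $X''$ are \'etale and are isomorphisms over $\{t_1=0\}$. Strict Nisnevich excision gives
\[ C(X)\simeq C(X'')\simeq C(X'). \]
Finally,
\[ C(X')\simeq\cofib\big(M(\Gm)\to M(\A^1,0)\big)\otimes M(D_1,D'\cap D_1), \]
which vanishes by Step 1.

\medbreak\noindent{\bf Step 3:} The functor $\omega_\sharp$ is an equivalence.

By Nisnevich excision and \eqref{eq:A1}, the functor $\lambda$ induces a colimit-preserving functor
\[ \lambda_\sharp:\DM(k,\Lambda)\to\lDM(k,\Lambda). \]
From \ref{L3} we obtain an equivalence $\omega_\sharp\lambda_\sharp\simeq\id$ and a natural transformation $\lambda_\sharp\omega_\sharp\to\id$. On the generator $M(X,D)$, the latter is the map \eqref{eq:open}. By Step 2 and \ref{L1}, it is an equivalence.
\end{proof}

\end{document}
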